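\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\sE}{\mathsf E}\newcommand{\sP}{\mathsf P}
\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\title{Quantum Diffusion Implies Extended States\\ in Five and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
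We consider the Anderson model on $\Z^d$, $d\ge5$, with an i.i.d.\ potential that contains a
Cauchy summand of any positive strength. We prove that if the averaged squared Green function has
a diffusion pole at one energy, then the spectrum is purely absolutely continuous at all nearby
energies and disorder strengths. The disorder is not assumed to be small. It follows that there is
no normal diffusion at a mobility edge, and that a diffusive metal cannot end abruptly: as the edge
is approached, the diffusion constant tends to zero or the scale on which diffusion sets in
diverges. The main tool is an isoperimetric inequality for the network $|G(x,y)|^2$, derived from
translation invariance and concentration of measure.
\end{abstract}

\section{The Anderson operator with a Cauchy component}

\subsection{The operator and its metallic phase}

On $\ell^2(\Z^d)$, $d\ge5$, let
\begin{equation}
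H_\lambda=\Delta+U+\lambda V,\qquad \lambda>0 .
\end{equation}
Here $\Delta$ is the adjacency operator, the $V_x$ are independent standard Cauchy variables, and
$U$ is an arbitrary real i.i.d.\ potential independent of $V$. The case $U=0$ is the Lloyd model
\cite{Lloyd}. The spectrum is almost surely $\R$.

A metal can be described by its spectrum or by its transport. For the first description, let
$\mathcal A$ be the set of pairs $(E,\lambda)$ that have an open neighbourhood $I\times I'$ such
that, for every $\lambda'\in I'$, the spectrum of $H_{\lambda'}$ in $I$ is almost surely purely
absolutely continuous. The boundary points of $\mathcal A$ are the \emph{mobility edges}.

For the second description we regularize the Green function by trading a part $\eta$ of the Cauchy
disorder for absorption:
\begin{equation}\label{eq:G}
G=(H_{\lambda-\eta}-E-i\eta)^{-1},\qquad \eta=\lambda e^{-t},\quad t\ge0 .
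\end{equation}
Then $\bar q=\E\Im G_{00}$ does not depend on $t$. Let $\mathsf L_t$ be the probability measure
that gives mass $\eta\,\E|G_{0y}|^2/\bar q$ to the point $\sqrt\eta\,y$. Normal diffusion at energy
$E$ is expressed by the \emph{diffusion pole}
\begin{equation}\label{eq:pole}
\frac{\eta}{\bar q}\sum_y e^{i\sqrt\eta\,k\cdot y}\,\E|G_{0y}|^2\ \longrightarrow\
\frac1{1+D|k|^2}\qquad(\eta\downarrow0),\qquad D>0 .
\end{equation}
That is, $\mathsf L_t$ tends to the law $\mathsf Y_D$ of a Brownian motion at an exponential time.
We need only a weak form of this property.

\begin{definition}\label{def:diff}
The pair $(E,\lambda)$ is \emph{diffusive} if, for some $D>0$ and the Prokhorov distance,
\[
\liminf_{t_*\to\infty}\frac1{t_*}\int_0^{t_*}\operatorname{dist}(\mathsf L_t,\mathsf Y_D)\,dt=0 .
\]
\end{definition}

We address two questions. Does diffusion imply absolutely continuous spectrum? And can the metal
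remain normal up to and including the mobility edge, as in Mott's picture of a discontinuous
transition \cite{Mott}, or is the edge a critical point, as in the scaling theory \cite{AALR}?

We prove that every diffusive pair belongs to the open set $\mathcal A$
(Theorem~\ref{thm:diff}). Thus the first answer is yes, and no mobility edge is diffusive
(Corollary~\ref{cor:edge}). We do not prove that the Kubo conductivity tends to zero at the edge:
a jump accompanied by a diverging length is not excluded.

\subsection{The flow of scales}

As $t$ grows, $G$ is a martingale with rank-one jumps (Section~\ref{sec:flow}). To each entry of
$G$ we attach a \emph{level}, which is roughly the logarithm of the number of resonances that share
the wave. In a metal, levels grow at speed $d/2-1$.

Two mechanisms sustain this growth. Where adjacent entries have very different levels,
hybridization favours the higher one (Section~\ref{sec:levels}). Where the levels are high and
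comparable, $|G|^2$ evolves like a classical Markov kernel (Section~\ref{sec:classical}), and its
spreading is controlled by the isoperimetric inequality of Section~\ref{sec:cuts}. Together they
show that nearly maximal levels at one large scale persist at all later scales. Diffusion supplies
that first scale. The results are stated and assembled in Section~\ref{sec:main}.

\subsection{Relation to earlier results}

On the insulating side the corresponding theory is classical. Localization follows from estimates
at one scale \cite{FS,ASFH} and from sufficiently slow transport \cite{GK}. On the metallic side no
deterministic argument is available, since operators with singular spectrum can have almost
ballistic transport \cite{Last}.

Results on the metallic phase of $\Z^d$ have concerned weak disorder. Diffusion in a
weak-coupling limit is due to Erd\H os, Salmhofer and Yau \cite{ESY}. A recent preprint
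\cite{OA3} obtains absolutely continuous spectrum for weak uniform disorder in $d\ge3$, and Gao
\cite{Gao} builds on its estimates to propose a proof of diffusion in that regime for $d=3$. Both
start from the free resolvent. A conditional criterion of a different kind, which involves a limit
of vanishing regularization, is given in \cite{JLW}. We know of no published result that derives
the spectral type from \eqref{eq:pole}, or that excludes \eqref{eq:pole} at a mobility edge.

We borrow several ideas. Absorption is exchanged for randomness in \cite{vSW,OA3}. Identity
\eqref{eq:ohm} below is an infinitesimal form of the port-closing comparison in \cite{OA2}. Its
use with plane waves, to control the variance of the profile of one column of $G$, appears in
\cite{Gao}. We prove the versions we need, and no theorem of these preprints is assumed.

\section{The resolvent as a jump process}\label{sec:flow}

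\subsection{Rank-one jumps}

Unless stated otherwise we work on the torus $\T=(\Z/R\Z)^d$. The matrix $G$ is symmetric. Put
\begin{gather*}
\psi_x=G\delta_x,\qquad q_x=\Im G_{xx}=\eta\|\psi_x\|^2,\qquad
\phi_x=\psi_x/\|\psi_x\|,\qquad m_x=\eta q_x,\\
\sigma_{xy}=\frac{G_{xy}}{\sqrt{q_xq_y}},\qquad P_{xy}=\eta^2|G_{xy}|^2,\qquad
\nu_x(y)=\frac{P_{xy}}{m_x}=m_y|\sigma_{xy}|^2 .
\end{gather*}
Then $\nu$ is a Markov kernel with reversible measure $m$ and Dirichlet form
$\cE(f)=\frac12\sum P_{xy}|f_x-f_y|^2$. The \emph{level} of a pair is
$h_{xy}=-\log|\sigma_{xy}|^2$. The level $h_x$ of a site is the smallest median of $h_{xy}$ under
$\nu_x$.

Realize $(\lambda-\eta)V_x$ as independent Cauchy processes, with L\'evy measure $dv/\pi v^2$, at
time $\lambda-\eta$. A jump $v$ at the site $a$ changes $G$ by
$-\psi_a\psi_a^{\mathsf T}/(v^{-1}+G_{aa})$. Write $v^{-1}+G_{aa}=q_a(u+i)$. In the time $t$, the
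jumps are
\begin{equation}\label{eq:jump}
\eta G\ \mapsto\ \eta G-\omega\,\phi_a\phi_a^{\mathsf T},\qquad \omega=\frac1{u+i},
\qquad\text{at rate } m_a\frac{du}{\pi}.
\end{equation}
With respect to $du/\pi$ we have $\int|\omega|^2=1$, $\int\omega^2=0$ and
$\mathrm{p.v.}\!\int\omega=-i$. Since $\partial G/\partial\eta=iG^2$, the decrease of $\eta$
exactly compensates the jumps. So $G$ and $q_x$ are martingales. In a jump, $\psi_x$ becomes
proportional to $\phi_x-\omega\sigma_{xa}\phi_a$, and $q_x$ is multiplied by
\begin{equation}\label{eq:rho}
\rho_x=\|\phi_x-\omega\sigma_{xa}\phi_a\|^2=1-\Im(\omega\sigma_{xa}^2).
\end{equation}

By \eqref{eq:jump}, the site $a$ contributes
$P_{xa}P_{ay}/m_a-P_{xy}(\one_{x=a}+\one_{y=a})$ to the drift of $P_{xy}$. Hence, for fixed $f$,
\begin{equation}\label{eq:ohm}
\text{drift of }\cE(f)=-\sum_a m_a|\nu_a(f)-f_a|^2\le0 .
\end{equation}
The same computation applies when the absorptions $\eta_a$ are lowered one site at a time, with
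$P_{xy}=\eta_x\eta_y|G_{xy}|^2$. Also, \eqref{eq:rho} gives
$|\sqrt{\rho_x}-1|\le|\omega|\min(|\sigma_{xa}|,|\sigma_{xa}|^2)$, and so
\begin{equation}\label{eq:sqrt}
\text{drift of }\sqrt{q_x}\ \ge\ -\tfrac12\zeta_x\sqrt{q_x},\qquad
\zeta_x=\sum_y\nu_x(y)\min(1,e^{-h_{xy}}).
\end{equation}

The \emph{pair law} $\sP_t$ is obtained by weighting the history up to time $t$ by $q_0/\E q_0$ and
then drawing $y$ from $\nu_0$. Translation invariance and the symmetry of $P$ show that $\sP_t$ is
unchanged when the roles of $0$ and $y$ are exchanged. We call this \emph{reversibility}.

\subsection{The diffusive scale}

With $\bar q$ taken on $\Z^d$, define the length $\ell$ and the mean mass $n$ of a cube of side
$\ell$ by
\begin{equation}
\ell^{-2}=\eta\min(\lambda,\bar q),\qquad n=\eta\bar q\,\ell^d\ge\ell^{d-2}.
\end{equation}
Thus $\log\ell$ and $\log n$ grow at speeds $1/2$ and $d/2-1$.

\begin{lemma}\label{lem:local}
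Fix $c>0$. If $\ell$ is large and $R\ge\ell^{1+c}$, then $\E q_0=\bar q(1+o(1))$ and
$\sE_t|y|^2\le C\ell^2$. For bounded Lipschitz $F$, the values of $\sE_tF(h_{0y})$ on $\T$ and on
$\Z^d$ differ by at most $C_F\,\ell/R$. The constants do not depend on $E,\lambda,U$.
\end{lemma}

\begin{proof}
Call a site open if its Cauchy process is at time $0$ and its absorption is $\lambda$. By the
Combes--Thomas argument, the resolvent decays through open regions at a rate
$c'\min(\lambda,1)\ge c'/\ell$. Since $1/\eta$ and $1/(\eta\bar q)$ are at most $\ell^2$, errors
that cross an open region of width $R/8$ are negligible. At $t=0$ all sites are open, which gives
the first claim.

At $t=0$ we have $\cE(f)=\frac12\lambda^2\|[f,G]\|_{HS}^2\le\frac12\|[f,\Delta]G\|_{HS}^2$. By
\eqref{eq:ohm}, for every choice of absorptions $\eta_a\le\lambda$,
\begin{equation}\label{eq:drude}
\E\,\cE(f)\le C\frac{\bar q}{\lambda}\sum_{x\sim y}|f_x-f_y|^2 .
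\end{equation}
The functions $f=e^{2\pi ix_j/R}$ give the second claim.

Let $\Lambda\supset\Lambda'\supset\Lambda''$ be concentric cubes of sides $R/2,R/4,R/8$, and let
$G^\Lambda$ be the resolvent with $\Lambda^c$ open. It is the conditional mean of $G$ given $U$
and $V|_\Lambda$. The Ward identity gives
\[
\eta^2\,\E\|(G-G^\Lambda)\delta_x\|^2=\eta(\lambda-\eta)\sum_{y\notin\Lambda}\E|G^\Lambda_{xy}|^2 .
\]
Apply \eqref{eq:drude} to a Lipschitz cutoff equal to $1$ on $\Lambda'$ and $0$ off $\Lambda$. It
shows that the sum of this expression over $x\in\Lambda'$ is at most $C\eta\bar qR^d(\ell/R)^2$.
The same holds on any larger torus with the same potentials near $\Lambda$, and the two matrices
$G^\Lambda$ agree on $\Lambda$ up to a negligible error.

By Cauchy--Schwarz, the two versions of $(P_{xy})$ and of $(m_x)$ on $\Lambda'$ therefore differ
in mean $\ell^1$ norm by a fraction $C\ell/R$ of the total mass. Pairs from $\Lambda''$ to the
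complement of $\Lambda'$ carry a fraction $C(\ell/R)^2$. Now use $h_{xy}=\log(m_xm_y/P_{xy})$ and
$p\min(1,|\log(p/p')|)\le C|p-p'|$, and let the larger torus tend to $\Z^d$.
\end{proof}

\section{The drift of levels}\label{sec:levels}

\subsection{Hybridization favours the higher level}

A \emph{profile} is a bounded $C^2$ function $g$ with $g'>0$ and $-g'/20\le g''\le c_0g'$. The
absolute constant $c_0\le1/20$ is fixed in the next proof.

\begin{lemma}\label{lem:drift}
There is an absolute constant $C_0$ such that, for every profile, the drift of
$q_x\sum_y\nu_x(y)g(h_{xy})$ is at least
\[
q_x\Big[\frac12\sum_{a,y}\nu_x(a)\nu_a(y)\big(g(h_{ay})-g(h_{xa})\big)_+
-C_0\sum_y\nu_x(y)g'(h_{xy})\Big].
\]
\end{lemma}

\begin{proof}
The summand is $\eta|G_{xy}|^2g(h_{xy})$, where
$e^{h_{xy}}=\eta^2\|\psi_x\|^2\|\psi_y\|^2/|G_{xy}|^2$. Its explicit dependence on $\eta$
contributes $-q_x\nu_x(y)(g+2g')(h_{xy})$.

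Fix $a$ and write $\sigma=\sigma_{xy}$, $h=h_{xy}$, $\alpha=\sigma_{xa}$, $\beta=\sigma_{ay}$ and
$h^*=\max(h_{xa},h_{ay})$. Let $A=\max(|\alpha|,|\beta|)$, so that $|\alpha\beta|^2=A^2e^{-h^*}$.
Put
\[
F(z,Y)=|z|^2g(\log Y-\log|z|^2),\qquad \sigma'=\sigma-\omega\alpha\beta,\qquad Y=\rho_x\rho_y .
\]
The jumps at $a$ contribute $q_xm_ym_aI$. Here $I$ is the $du/\pi$ integral of
$F(\sigma',Y)-F(\sigma,1)$ minus its real-linear Taylor term in $\omega$. We split $I$ in three
parts and use Lemma~\ref{lem:int}, in which $\mathcal L=|\log Y|e^{|\log Y|/20}$.

First, $F(\sigma,Y)-F(\sigma,1)=|\sigma|^2g'(h)(\log Y+O(\mathcal L^2))$. After the linear term is
subtracted, the integral is at least $-CA^2|\sigma|^2g'(h)$.

Second, $(D_zF(\sigma,Y)-D_zF(\sigma,1))[\sigma'-\sigma]$ has modulus at most
$Cg'(h)|\sigma\omega\alpha\beta|\mathcal L$. Its integral is at most $CA^2g'(h)e^{-h/2-h^*/2}$.
As $g'(h)e^{-h/2}$ is decreasing, this is at most
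$CA^2|\sigma|^2g'(h)+C|\alpha\beta|^2g'(h^*)$.

The third part is $F(\sigma',Y)-F(\sigma,Y)-D_zF(\sigma,Y)[\sigma'-\sigma]$. The Hessian of $F$ in
$z$ has eigenvalues $2(g-g')$ and $2g-6g'+4g''$. Both are at least $2(g-4g')$, which is an
increasing function. On the segment from $\sigma$ to $\sigma'$, the argument of $g$ is at least
$\min(h,h^*)-\xi$, where $e^\xi=4(1+|\alpha|^2)(1+|\beta|^2)/Y\ge1$. Since
$\int e^{\xi/20}|\omega|^2du\le C$, the integral is at least
$|\alpha\beta|^2(g-Cg')(\min(h,h^*))$. If $h<h^*$, then
$(g-Cg')(h)\ge g(h^*)-C'g'(h)e^{h^*-h}$.

Altogether,
\[
I\ge|\alpha\beta|^2(g-Cg')(h^*)-C(|\alpha|^2+|\beta|^2)|\sigma|^2g'(h).
\]
Sum over $a$ and $y$, using $\sum_am_a|\alpha|^2=\sum_am_a|\beta|^2=1$. Finally, use
$g'(h^*)\le g'(h_{xa})+c_0(g(h^*)-g(h_{xa}))$ and take $c_0\le1/(2C)$.
\end{proof}

\subsection{Quiet times}

Let $g$ be a profile with $|g''|\le\gamma g'$, where $\gamma$ is small. Let $0<v<d/2-1$ and
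$g_t(h)=g(h-vt)$. With $y,y'$ drawn independently from $\nu_0$, define the continuous functions
\[
W(t)=\sE_tg_t(h_{0y}),\qquad J(t)=\sE_tg_t'(h_{0y}),\qquad
S(t)=\sE_t|g_t(h_{0y})-g_t(h_{0y'})| .
\]
Lemma~\ref{lem:drift} and reversibility give, in integrated form,
\begin{equation}\label{eq:W}
\dot W\ge\tfrac14S-(C_0+d)J .
\end{equation}
Call $t$ \emph{quiet} if $S\le4(C_0+d+1)J$. At all other times $\dot W>J$.

For a given $t$ put $w_x=g_t'(h_x)$ and $\bar w=\sE_tw_0$. In what follows $h_x$ and $w_x$ keep
their values from time $t$. Let $\sP^w_s$ be $\sP_{t+s}$ reweighted by $w_0/\bar w$.

\begin{lemma}\label{lem:quiet}
At a quiet time $J\le2\bar w$, and with $C$ depending only on $d$,
\begin{gather}
\sE_t|g_t(h_{0y})-g_t(h_0)|\le C\bar w,\label{eq:q1}\\
\sE^w_0\min\big(|h_{0y}-h_0|+|h_{0y}-h_y|,\ 1/\gamma\big)\le C .\label{eq:q2}
\end{gather}
\end{lemma}

\begin{proof}
A median minimizes the mean absolute deviation, so the left side of \eqref{eq:q1} is at most $S$.
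Since $|g'(h)-g'(h')|\le\gamma|g(h)-g(h')|$, we get $|J-\bar w|\le\gamma S$. This proves the first
two claims. Next, $g'(h)\min(|h-h'|,1/\gamma)\le e|g(h)-g(h')|$, which bounds the first term in
\eqref{eq:q2}. For the second, note that $w_0\le e\,g_t'(h_{0y})$ when $|h_{0y}-h_0|\le1/\gamma$,
and use the same inequality with reversibility.
\end{proof}

\section{The classical limit}\label{sec:classical}

Fix $T\ge1$, and put $K=e^T$ and $\theta_1=1-1/K$. From the kernel $\nu$ at time $t$ form
\begin{equation}\label{eq:Q}
Q'=K^{-1}\sum_{k\ge0}\theta_1^k\nu^k,\qquad Q=Q'\nu,\qquad
Q_x(y)=K^{-1}m_y\,e^{-\hat h_{xy}} .
\end{equation}
The last equation defines the symmetric \emph{classical level} $\hat h_{xy}$. It is the level one
would find at time $t+T$ without interference. Let $\hat\sP^w$ be $\sP_0^w$ with $y$ drawn from
$Q_0$ in place of $\nu_0$.

\begin{lemma}\label{lem:classical}
Consider a sequence of tori, parameters, times and profiles with $\gamma\to0$. Suppose that under
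$\sP^w_0$ we have $h_0\to\infty$ in probability, while $h_{0y}-h_0$ and $h_y-h_0$ are tight. Then:
\begin{enumerate}
\item $(h_0-h_{0y})_+$ is tight under $\sP^w_s$, uniformly in $0\le s\le T$.
\item For an absolute constant $C$ and every $p\in\R$,
\[
\sP^w_T(h_{0y}\le h_0+p)\le\hat\sE^w\min\big(1,Ce^{h_0+p-\hat h_{0y}}\big)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_*(h)=1/(1+e^{-h})$. Conditionally on time $t$, apply Lemma~\ref{lem:drift} to the profile
$g_*(L+(h-h_0)/L)$. Its mean is initially close to $1$ for large $L$, and it drops by at most
$C_0T/L$. This proves part 1. The proof of part 2 has five steps. Constants may depend on $T$,
except in Step 5.

\emph{Step 1: normalization.} Use the time $\theta=1-e^{-s}\in[0,\theta_1]$. Put $\mu=m(t)$,
$r_x=q_x/q_x(t)$ and $z_{xy}=G_{xy}/\sqrt{q_x(t)q_y(t)}$. Norms and products of kernels refer to
the measure $\mu$, while $|z|^2$ is taken entrywise. The martingale $z_{bc}$ jumps by
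$-\omega z_{ab}z_{ac}/r_a$ at rate $r_a\mu_a\,du/\pi$, and
\begin{equation}\label{eq:bessel}
\|z_{b\cdot}\|_2^2=\frac{r_b}{1-\theta},\qquad \|z\|_{2\to2}\le K .
\end{equation}
Write $\Sigma$ for the sum over jumps, $\sum_ar_a\mu_a\int du/\pi$. The variance rate of $z$ is the
kernel $\cV=|z|^2r^{-1}|z|^2$.

Fix a large $L$. For $j\in\R$ let $\Omega=\{x:j\le h_x\le j+L\}$ and $\tau=e^{L-j}$. Means will be
taken with the weight $g_t'(j)\one_\Omega(0)\mu_0\,dj\,d\mathbb P$, normalized. As $\gamma\to0$,
this weighting of the disorder is asymptotically the one by $w_0q_0(t)$. After discarding values
of $j$ of total weight $o(1)$, we have $\tau\to0$ uniformly. For a kernel $A$, let $[A]$ be the
mean of $\|A_{0\cdot}\|_1$. For covariant kernels supported in $\Omega\times\Omega$ it is invariant
under transposition. The symbol $\delta$ denotes any quantity whose upper limit along the sequence
tends to $0$ as $L\to\infty$.

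By part 1 and \eqref{eq:sqrt}, the mean of $\sqrt{r_0}$ tends to $1$. So $r_0\to1$ in mean, and by
Doob's inequality $\sup_\theta|r_0-1|\le\eps_1$ with probability $1-o(1)$, for some $\eps_1\to0$.
At each time, with the additional weight $r_0$ and with $y$ drawn from $\nu_0$, we have
\begin{equation}\label{eq:facts}
\Pr\big(y\notin\Omega\ \text{ or }\ |z_{0y}|^2>e^{-L/2}\tau\big)\le\delta,\qquad
\Pr\big(y\in\Omega,\ |z_{0y}|^2>\tau^{3/4}\big)=o(1).
\end{equation}
Indeed, $\Pr(y\notin\Omega)\le\delta$ initially by the tightness of $h_y-h_0$, and it grows by a
factor at most $K$, by \eqref{eq:ohm} with $f=\one_\Omega$. The other two bounds follow from
part 1.

\emph{Step 2: a truncated martingale.} Let $f_{ab}=z_{ab}\one(|z_{ab}|^2\le\tau^{3/4})$. We define
a symmetric martingale $\hat z$ together with indicators $\iota_b,\iota_{bc}$ of \emph{active}
sites and pairs. Initially the active sites are those of $\Omega$, the active pairs are those in
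$\Omega\times\Omega$ with $|z_{bc}|^2\le\tau$, and $\hat z_{bc}=\iota_{bc}z_{bc}$. The compensated
jumps of $\hat z$ are
\[
e_{bc}=-\omega\,\iota_a\iota_{bc}f_{ab}f_{ac}/r_a .
\]
A site $b$ is deactivated for good, with all its pairs, once $|r_b-1|>\eps_1$ or
$\|\hat z_{b\cdot}\|_2^2>(1+\frac1{2K})/(1-\theta)$. A pair is also deactivated once
$|\hat z_{bc}|^2>\tau$. Since $|e_{bc}|\le2\tau^{3/4}$ and $\|e_{b\cdot}\|_2^2\le C\tau^{3/4}$, the
kernel $B=|\hat z|^2$ always satisfies
\begin{equation}\label{eq:B}
B_{bc}\le2\tau,\qquad \|B_{b\cdot}\|_1\le\frac{1+1/K}{1-\theta}.
\end{equation}

Let $\hat\cV=\Sigma|e|^2$, and let $\pi(\theta)$ be the probability that $0$ is inactive. The
variance rate of $z-\hat z$ is $\cV-\hat\cV$. Its mean $[\cV-\hat\cV]$ is at most $K^2$ times the
probability that a two-step path $0,a,c$ of $\nu$ meets an inactive site, uses a truncated entry,
or has an inactive pair $(0,c)$. The first two events have probability at most $\delta+C\pi$, by
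\eqref{eq:facts} and reversibility. Outside them, the third confines $c$ to a set of measure
$C/\tau$, by \eqref{eq:B}. Paths with $|z_{0a}|^2\le e^{-L/2}\tau$ give $c$ a density at most
$Ce^{-L/2}\tau$. So the third event adds $\delta$.

Thus $[|z-\hat z|^2]\le\delta+C\int_0^\theta\pi$. On the other hand, \eqref{eq:bessel} and Doob's
inequality give $\pi\le o(1)+C[|z-\hat z|^2]$. By Gronwall's lemma both quantities are at most
$\delta$. Then $[|z|^2-B]\le\delta$ by Cauchy--Schwarz, and the bounds on row sums yield
\begin{equation}\label{eq:close}
[\cV-B^2]+[\hat\cV-B^2]\le\delta .
\end{equation}

\emph{Step 3: cancellations.} The jump of $B$ is $X=X'+|e|^2$, where
$X'_{bc}=2\Re(\overline{\hat z_{bc}}e_{bc})$. Its absolute row sums, and hence its operator norm,
are at most $C\tau^{3/8}$. Since $|X|\le C\sqrt\tau|e|$, we have for every $y$ and $l\ge0$
\begin{equation}\label{eq:K0}
\Sigma\|(B^lX)_{y\cdot}\|_2^2\le C_l\,\tau .
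\end{equation}
We claim that for every $l\ge1$
\begin{equation}\label{eq:K1}
\tau^{-1}\Sigma\Big(\|(B^lX)_{0\cdot}\|_2^2+\|(XB)_{0\cdot}\|_2^2+\|(X^2)_{0\cdot}\|_2^2\Big)\to0
\ \text{ in mean},\qquad [\Sigma X^2]\to0 .
\end{equation}

Fix a site $c$ and a function $0\le F\le C\tau$, and consider
$\Sigma|\sum_b\mu_bF_bX_{bc}|^2$. In $X'$, replace $f_{ab}$ by $z_{ab}$ and use
$|f_{ac}|^2\le\tau^{3/4}$. The operator bound in \eqref{eq:bessel} then controls the sum over $a$
and gives $C\tau^{3/4}\sum_b\mu_bF_b^2B_{bc}$. For the replacement error and for $|e|^2$, apply
Cauchy--Schwarz in $b$. The result is
\[
\Sigma\Big|\sum_b\mu_bF_bX_{bc}\Big|^2\le C\tau\sum_b\mu_bF_bA_{bc},\qquad
A_{bc}=\tau^{3/4}(B+\hat\cV)_{bc}+\iota_{bc}\sum_a\iota_a\mu_a|z_{ab}-f_{ab}|^2|f_{ac}|^2 .
\]
By \eqref{eq:facts}, $[A]\to0$. Taking $F=(B^l)_{0\cdot}$ and integrating over $c$ bounds the first
term in \eqref{eq:K1}. Taking $c=0$, $F=B_{\cdot y}$ and integrating over $y$ bounds the second.
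The third follows from \eqref{eq:K0} and the operator norm of $X$.

In $[\Sigma X^2]$, the terms that contain $|e|^2$ are $O(\tau^{3/8})$. Since $\int\omega^2du=0$,
the remaining term is
\[
(\Sigma X'^2)_{0y}=2\Re\sum_c\mu_c\,\iota_{0c}\iota_{cy}\,\overline{\hat z_{0c}}\,\hat z_{cy}
\sum_a\frac{\iota_a\mu_a}{r_a}f_{a0}|f_{ac}|^2\overline{f_{ay}} .
\]
Replace $f_{ay}$ by $z_{ay}$. By \eqref{eq:bessel}, the inner sum then has squared $L^2$ norm in
$y$ at most $C\tau^{3/4}\sum_a\iota_a\mu_a|f_{a0}f_{ac}|^2$. Cauchy--Schwarz in $y$ and then in $c$
gives an $L^1$ norm $O(\tau^{3/8})$. In the replacement error, apply Cauchy--Schwarz over the
active triples $a,c,y$ to the factors $|f_{a0}f_{ac}\hat z_{cy}|$ and
$|\hat z_{0c}f_{ac}(z_{ay}-f_{ay})|$. The first has bounded norm, and the norm of the second tends
to $0$ in mean by \eqref{eq:facts}. This proves \eqref{eq:K1}.

\emph{Step 4: the hierarchy.} Call a kernel $A$ \emph{negligible} if
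$[(|A|-\eps\tau)_+]\le\delta$ for every fixed $\eps>0$. For $k\ge2$ expand the jump
$(B+X)^k-B^k$ into words. Each word begins with $B^lX$ for some $l\ge1$, with $XB$, or with $X^2$.
By \eqref{eq:K1}, the martingale part of $(B^k)_{0\cdot}$ has squared $L^2$ norm $o(\tau)$ in mean.
It is therefore negligible.

By \eqref{eq:close}, the words with one $X$ give the drift $kB^{k+1}$, up to an error $C_k\delta$.
The word $X^2B^{k-2}$ is negligible by the last part of \eqref{eq:K1}. Split any other word just
before its last $X$. By Cauchy--Schwarz, \eqref{eq:K1} and \eqref{eq:K0}, its contribution to the
drift of row $0$ has supremum $o(\tau)$ in probability. Its $L^1$ norm is bounded, because
$\Sigma\|(X^2)_{b\cdot}\|_1$ and the longer words obey the estimate
\[
\Sigma\sum_{c,c'}\mu_c\mu_{c'}|X_{bc}|\,\Pi_{cc'}\|X_{c'\cdot}\|_1\le C
\]
for $\Pi$ any fixed power of $B$ (the identity included). This follows by Cauchy--Schwarz from
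$|X|\le2|\hat z||e|+|e|^2$ and $\Sigma\|X_{c'\cdot}\|_1^2\le C$. So these words are negligible too.
Hence, up to negligible terms,
\[
B^k(\theta)=B^k(0)+k\int_0^\theta B^{k+1}(\theta')\,d\theta',\qquad k\ge2 .
\]
Iterate $k$ times, starting from $B^2$. By \eqref{eq:B}, the remainder has $L^1$ norm at most
$Ck^2(\theta_1(1+1/K))^k$, which tends to $0$. Now use $B(0)\le|z(0)|^2$ and \eqref{eq:close}. With
\[
\mathcal B=|z(0)|^2+\int_0^{\theta_1}\cV\,d\theta,\qquad
\Gamma=\sum_{k\ge0}\theta_1^k(|z(0)|^2)^{k+1}=e^{-\hat h},
\]
we conclude that $(\mathcal B-\Gamma)_+$ is negligible.

\emph{Step 5: single entries.} Let $\tau_1=e^{-h_0-p}$, so that $\tau/\tau_1\le e^{2L+p}$. Given
the data at time $t$, the variables $|z_{0y}(\theta_1)|^2$ and $\mathcal B_{0y}$ have the same
mean. The set of $y$ with $\Gamma_{0y}\ge\tau_1$ has measure at most $K/\tau_1$. On this set the
mean mass of $|z_{0\cdot}|^2$ is therefore at most that of $\Gamma_{0\cdot}$, plus
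$\delta+K\eps e^{2L+p}$.

For the other $y$, stop $z_{0y}$ when its accumulated variance, including $|z_{0y}(0)|^2$, reaches
$\Gamma_{0y}+\eps\tau$. Omit also the jumps that were omitted in $\hat z$. The resulting martingale
$\tilde z$ has $[|z-\tilde z|^2]\le\delta$. Rosenthal's inequality bounds the conditional mean of
$|\tilde z_{0y}|^4$ by that of $C(\Gamma^2_{0y}+\eps\tau(\Gamma_{0y}+\mathcal B_{0y}))$, with $C$
absolute. Use
\[
|z|^2\one(|z|^2\ge\tau_1/2)\le C|\tilde z|^4/\tau_1+C|z-\tilde z|^2 .
\]
At the final time, $r_0\nu_0(y)=K^{-1}\mu_y|z_{0y}|^2$ and $e^{-h_{0y}}=|z_{0y}|^2/(r_0r_y)$. Pass
to the limit along the sequence, then let $\eps\to0$, and then $L\to\infty$.
\end{proof}

\section{Minimal cuts and isoperimetry}\label{sec:cuts}

\subsection{An inequality valid at every disorder}

Let $N=\E m(\T)$ and $P(B,B')=\sum_{x\in B,y\in B'}P_{xy}$, and put $\kappa=2^{-d-7}$. An event is
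\emph{overwhelming} if it fails with probability $O(R^{-k})$ for every $k$.

\begin{proposition}\label{prop:iso}
Fix $\eps\in(0,1)$ and a power of two $M$, and assume $N\ge R^{d-2}$. On an overwhelming event the
following holds. If $e^h\ge NR^{-16\kappa}$, and $B\subset\T$ has $\ell^\infty$ diameter at most
$R/8$ and $m(B)\le e^hM^d/8$, then
\begin{equation}\label{eq:iso}
m\{y\in B:h_y\ge h\}\le C_d\big(\eps^{-1}M\,P(B,B^c)+\eps\,m(B)\big).
\end{equation}
\end{proposition}

The idea is that a minimal cut cannot be pinned, since its location would break translation
invariance. So it can be moved almost continuously through $B$, and used to slice $B$.

\begin{proof}
Changing one potential value changes the contraction $\eta G$ by a rank-one matrix of norm at most
$1$, as in \eqref{eq:jump}. So each $P(B,B')=\|\one_B\eta G\one_{B'}\|_{HS}^2$, and each
$m(B)=P(B,\T)$, changes by at most $3$. Call two potentials \emph{close} if they differ at no more
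than $R^{d/2+1/8}$ sites. Since $d\ge5$, all these quantities then differ by at most $NR^{-1/4}$.
By the bounded differences inequality \cite{McD}, it is overwhelmingly likely that the potential is
close to a given set of probability at least $1/4$. In particular, $m(\T)\le3N$ is overwhelming.

Call a random set $A$ \emph{$\alpha$-stable} if there is an overwhelming event on which close
potentials give sets whose symmetric difference has mass at most $\alpha N$.

\emph{Cuts move continuously.} Let $A$ be $\alpha$-stable, with $\alpha\ge R^{-1/4}$, and covariant
under translations in direction $i$. Put $\beta=\eps/M$. For $k\in\Z/R\Z$ and $p\in\R$, let
$\Phi_k(p)$ be the minimum over $Z\subset A$ of the submodular function
\begin{equation}\label{eq:cut}
P(Z,A\setminus Z)+\beta\sum_{x\in Z}m_x\Big(p-\cos\frac{2\pi(x_i-k)}R\Big).
\end{equation}
The function $\Phi_k$ is concave, with slopes in $[0,\beta m(\T)]$. Its second difference
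\[
\Xi_k=2\Phi_k(p)-\Phi_k(p+\sqrt\alpha)-\Phi_k(p-\sqrt\alpha)\ge0
\]
has integral over $p$ at most $\alpha\beta m(\T)$. So we can fix a non-random $p\in[-1/4,1/4]$
with $\E\,\Xi_k\le2\alpha N$. By covariance this holds for all $k$. By stability, $\Xi_k$ differs
by at most $C\alpha N$ between close potentials in the overwhelming event. Markov's inequality and
concentration now show that $\max_k\Xi_k\le C\alpha N$ is overwhelming.

Suppose $Z$ and $Z'$ both minimize \eqref{eq:cut} up to $C\alpha N$. Test $\Phi_k(p+\sqrt\alpha)$
with $Z\cap Z'$ and $\Phi_k(p-\sqrt\alpha)$ with $Z\cup Z'$. Submodularity gives
\[
\beta\sqrt\alpha\;m(Z\triangle Z')\le\Xi_k+C\alpha N .
\]
Let $Z_k$ be the largest minimizer. Both $Z_{k+1}$ and the trace on $A$ of the minimizer for a close
potential are approximate minimizers. Hence $m(Z_k\triangle Z_{k+1})\le C\sqrt\alpha N$, and $Z_k$
is $C\sqrt\alpha$-stable. Here $C$ depends on $\beta$. The set $Z_k$ inherits the covariance of
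$A$ in the other directions.

Start with $A=\T$ and $i=1$. For the next direction, let $A$ range over all intersections of
$\log_2M$ sets of the form $Z_k$ or $A\setminus Z_k$. Continue through all $d$ directions. These
sets have polynomially many non-random indices, so all the bounds hold on one overwhelming event.
On it, consecutive cuts always differ by a mass at most $CNR^{-32\kappa}$.

\emph{Slicing.} Let $B\subset A$ have diameter at most $R/8$, and put $\partial=P(B,A\setminus B)$.
Comparing $Z_k$ with $Z_k\setminus B$ gives
\[
P(B\cap Z_k,B\setminus Z_k)+\beta\sum_{x\in B\cap Z_k}m_x\Big(p-\cos\frac{2\pi(x_i-k)}R\Big)
\le\partial .
\]
So each cut has weight at most $\partial+2\beta m(B)$ inside $B$. For $k$ antipodal to $B$ we also
get $m(B\cap Z_k)\le4\partial/\beta$. For $k$ at the position of $B$, comparison with $Z_k\cup B$
gives $m(B\setminus Z_k)\le4\partial/\beta$. Mark these two subsets as exceptional.

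As $k$ varies, $Z_k$ bisects any set of unmarked points of $B$, up to an error $CNR^{-32\kappa}$.
Thus $M-1$ cuts divide $A$ into $M$ slices $A_j$ that carry equal shares of the unmarked mass, up to
such an error. Since $\sum_jP(B\cap A_j,A_j\setminus B)\le\partial$, we may repeat the construction
for each $B\cap A_j\subset A_j$ in the next direction.

After $d$ rounds, with $\partial=P(B,B^c)$, the marked mass is at most $8d\,\partial/\beta$. The
weight cut inside $B$ is at most $dM(\partial+2\beta m(B))$. Each cell has unmarked mass at most
$M^{-d}m(B)+CNR^{-32\kappa}\le e^h/4$.

If $h_y\ge h$, at least half of $\nu_y$ has density at most $e^{-h}$ with respect to $m$. So at
least a quarter of $\nu_y$ lies outside the unmarked part of the cell of $y$. Summing over $y$ with
the weights $m_y$ gives \eqref{eq:iso}.
\end{proof}

\subsection{Spreading of the classical kernel}

Fix $v'\in(v,d/2-1)$. Call the ordered pair $(x,y)$ \emph{narrow} if
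\[
|h_x-h_y|\le2dT\qquad\text{and}\qquad h_y-2dT\le\hat h_{xy}\le h_y+v'T .
\]

\begin{lemma}\label{lem:narrow}
There is $c>0$, depending on $d$ and $v'$, such that for each large fixed $T$ the following is
overwhelming when $N\ge R^{d-2}$. If $h_x\ge\log(NR^{-16\kappa})+5dT$ and
$Q_x(|y-x|>R/16)\le K^{-1/2}$, then $Q_x\{y:(x,y)\text{ is narrow}\}\le C_dTK^{-c}$.
\end{lemma}

\begin{proof}
Define $c$ by $v'+1=d(\frac12-2c)$. Take $\eps=K^{-c}$, and let $M$ be the least power of two with
$M^d\ge32K^{v'+1}$. The density $f=Q_x/m$ solves $f+(K-1)(1-\nu)f=\nu_x/m$. Pairing this equation
with $\min(f,2\vartheta)$ gives $\cE(\min(f,2\vartheta))\le2\vartheta/(K-1)$.

We have $m\{f>\vartheta\}\le1/\vartheta$. By the coarea formula and Cauchy--Schwarz, some set
$\{f>\vartheta'\}$ with $\vartheta\le\vartheta'\le2\vartheta$ has boundary weight at most
$C/(\vartheta\sqrt K)$. The same is true of its intersection $B$ with $\{|y-x|\le R/16\}$.

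If $(x,y)$ is narrow and $2\vartheta<f(y)\le4\vartheta$, then $h_y\ge h$, where
$e^{-h}=4\vartheta K^{v'+1}$. Only $C_dT$ dyadic values of $\vartheta$ occur, and they all have
$h\ge h_x-5dT$. For each of them, \eqref{eq:iso} bounds the $Q_x$-mass of these $y\in B$ by
$C(M/(\eps\sqrt K)+\eps)\le CK^{-c}$.
\end{proof}

\section{The main results}\label{sec:main}

\subsection{Growth of levels}

\begin{proposition}\label{prop:growth}
Let $0<v<v'<d/2-1$ and $\eps=(v'-v)/(4d)$. For every large $T$ there is $\gamma_0>0$, depending
only on $d,v,v',T$, with the following property. Suppose that $\gamma\le\gamma_0$, that $t$ is
quiet, and that
\begin{equation}\label{eq:regular}
\sP^w_0(h_0\le1/\gamma_0)\le\gamma_0,\qquad \hat\sP^w\big((0,y)\text{ is narrow}\big)\le\eps .
\end{equation}
Then $W(t+s)-W(t)\ge\frac1{3T}\int_t^{t+s}J$ for some $s\in(0,T]$.
\end{proposition}

\begin{proof}
It suffices to prove the conclusion eventually along any sequence that satisfies the hypotheses
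with $\gamma_0\to0$. By Lemma~\ref{lem:quiet}, Lemma~\ref{lem:classical} applies. Write $g$ for
$g_t$. Constants $C$ depend only on $d$. Let $\chi$ be the truncation of a real number to
$[-L,L]$, and use $\delta$ as in Section~\ref{sec:classical}.

\emph{The classical gain.} Since $h_y-h_0$ is tight, $w_y/w_0\to1$ in probability along one step of
$\nu$. By induction both facts extend to any fixed number of steps, and hence to $Q$. So
$\hat\sP^w$ is asymptotically reversible.

The part of $\nu_x$ with density at most $\tau$ contributes at most $\tau$ to the density of $Q_x$.
Therefore $Q_x(e^{-\hat h_{xy}}>2K\tau)\le2\nu_x(e^{-h_{xy}}>\tau)$. By \eqref{eq:q2} and
reversibility, the variable $\xi=(\max(h_0,h_y)-T-\hat h_{0y})_+$ satisfies
$\hat\sE^w\min(\xi,L)\le C+o(1)$.

We always have $\hat h_{0y}\ge\max(h_0,h_y)-T-\xi$. If neither $(0,y)$ nor $(y,0)$ is narrow, then
$|h_0-h_y|>2dT$, or $\xi\ge(2d-1)T$, or $\hat h_{0y}\ge\max(h_0,h_y)+v'T$. In every case
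\[
\hat h_{0y}-h_0\ge\tfrac12(h_y-h_0)+v'T-2\xi-\tfrac d2T\,\one\big((0,y)\text{ or }(y,0)
\text{ is narrow}\big).
\]
The first term is tight and asymptotically symmetric. So
$\hat\sE^w\chi(\hat h_{0y}-h_0)\ge(v'-d\eps)T-C-\delta$. Integrating part 2 of
Lemma~\ref{lem:classical} over $|p|\le L$ gives
\begin{equation}\label{eq:gain}
\sE^w_T\,\chi(h_{0y}-h_0)\ge(v'-d\eps)T-C-\delta .
\end{equation}

\emph{No mass is lost to low levels.} Split $g=g_1+g_2$, where $g_2(-\infty)=0$ and
\[
g_1'=\varphi g',\qquad \varphi(h)=\big(1+e^{(h-h_0+L)/40}\big)^{-1}.
\]
As $\gamma\to0$, uniformly for $h\le h_0+L$, the ratio $g_2(h)/w_0$ is asymptotically between
$(h-h_0+L)_+$ and $(h-h_0+L)_++C$. By \eqref{eq:q1} and \eqref{eq:gain},
\[
\sE_tg_2(h_{0y})\le\bar w(L+C),\qquad
\sE_{t+T}\,g_2(h_{0y}-vT)\ge\bar w\big(L+(v'-v-d\eps)T-C-\delta\big).
\]
The function $g_1$ is a profile. Put $g_3=g_1(\infty)-g_1\ge0$. By \eqref{eq:q1}, the mean of $g_3$
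at time $t$ is at most $C\bar w$. Also
\begin{equation}\label{eq:g3}
(g(h_0)-g(h))_+\le g_3(h)+C_Lw_0,\qquad g_1'\le w_0\varphi+\gamma(g_3+C_Lw_0).
\end{equation}
By part 1 of Lemma~\ref{lem:classical}, $\sE^w_s\varphi(h_{0y}-vs)\le\delta$. Lemma~\ref{lem:drift}
and Gronwall's lemma now show that $\sE_{t+s}\,g_3(h_{0y}-vs)$ increases by at most $\delta\bar w$
on $[0,T]$. Choose $T$ large and then $L$ large. Adding the two parts gives
$W(t+T)-W(t)\ge\bar w$.

Let $s$ be the first time at which the increment of $W$ equals $\bar w$. We have
$g'(h)\le w_0+\gamma|g(h)-g(h_0)|$. Up to time $t+s$, the mean of $g(h_{0y}-vs')-g(h_0)$ is at most
$C\bar w$, and by \eqref{eq:g3} the mean of its negative part is at most $C_L\bar w$. So
$J\le3\bar w$ on $[t,t+s]$, which proves the claim.
\end{proof}

We use the proposition as follows. Let $b\ge0$ be bounded and lower semicontinuous. Suppose that at
every quiet time of $[t_1,t_2+T]$, either \eqref{eq:regular} holds or $J\le b$. Then there is
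$t\in[t_2,t_2+T]$ with
\begin{equation}\label{eq:continue}
W(t)\ge W(t_1)+\frac1{3T}\int_{t_1}^tJ-(C_0+d+2)\int_{t_1}^tb .
\end{equation}
Indeed, the times that satisfy \eqref{eq:continue} form a closed set containing $t_1$. By
\eqref{eq:W} or by Proposition~\ref{prop:growth}, each of them up to $t_2$ is followed by another
within time $T$.

\subsection{Extended states from a single scale}

\begin{theorem}\label{thm:crit}
For $d\ge5$ there are $\eps_0>0$ and $\ell_0<\infty$, depending only on $d$, with the following
property. Suppose that on $\Z^d$, at one time $t_0$ with $\ell\ge\ell_0$,
\begin{equation}\label{eq:crit}
\sP_{t_0}\Big(|G_{0y}|^2>\frac{\ell^{\kappa}}{n}\,\Im G_{00}\,\Im G_{yy}\Big)\le\eps_0 .
\end{equation}
Then $(E,\lambda)\in\mathcal A$.
\end{theorem}

\begin{proof}
Let $\bar h(t)=\log n-2\kappa\log\ell$, which moves at speed $v=d/2-1-\kappa$. Put
$v'=v+\kappa/2$. Take $T$ so large that Proposition~\ref{prop:growth} applies and the bound of
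Lemma~\ref{lem:narrow} is at most $\eps/2$. Let $\gamma=\gamma_0$ and
$g_t(h)=g_*(\gamma(h-\bar h(t)))$.

For large $\ell_0$, \eqref{eq:crit} gives $W(t_0)>1-2\eps_0$ on $\Z^d$. At a fixed time, the columns
of $G$ are norm continuous in $(E,\lambda)$, and hence $W$ is continuous too. So this inequality
and $\ell\ge\ell_0/2$ hold in a neighbourhood of $(E,\lambda)$. What follows is uniform in that
neighbourhood.

\emph{Persistence.} On an interval $[t_1,t_1+2T]$ with $t_1\ge t_0$, use a torus with
$R\asymp\ell^{1+8\kappa/d}$. Then $NR^{-16\kappa}\le Cn\ell^{-8\kappa}$. Sites with
$h_x\le\bar h-2\kappa\log\ell$ have $w_x\le\ell^{-2\kappa\gamma}$. All other sites satisfy the
first hypothesis of Lemma~\ref{lem:narrow}. By Lemma~\ref{lem:local}, its second hypothesis fails
with probability at most $C_T(\ell/R)^2$. Hence there is $c=c(d)>0$ such that \eqref{eq:regular}
holds at every quiet time with $J>\ell^{-c}$.

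Apply \eqref{eq:continue} with $b=\ell^{-c}$ and $t_2=t_1+T$. Transfer $W$ and $J$ to $\Z^d$ by
Lemma~\ref{lem:local}, and iterate. The errors form a geometric series, and $W\le1$. So for large
$\ell_0$,
\begin{equation}\label{eq:Jint}
\int_{t_0}^\infty J\,dt\le9T\eps_0\qquad\text{on }\Z^d .
\end{equation}

\emph{The local density of states stays positive.} Fix $t>t_0$ and a very large torus. By
\eqref{eq:W} and \eqref{eq:Jint}, $\int_{t_0}^t(S+J)\le C\eps_0$. Let
$X=\sum_y\nu_0(y)g_s(h_{0y})$ at time $s$. Under the weight $q_0$, Lemma~\ref{lem:drift} makes $X$ a
submartingale, up to a term of total mean $C\int J$. So $X\ge3/4$ throughout $[t_0,t]$, except with
$\sP_t$-probability $C\eps_0$.

While $X\ge3/4$, we have $\nu_0(h_{0y}\le\bar h)\le4\sum_{y,y'}\nu_0(y)\nu_0(y')|g_s(h_{0y})-
g_s(h_{0y'})|$. Moreover, $\zeta_0\le e^{-\bar h}+\nu_0(h_{0y}\le\bar h)$. Let $t'$ be the time at
which $\int_{t_0}\zeta_0$ reaches $1/10$. For small $\eps_0$ and large $\ell_0$ it follows that
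$\sP_t(t'<t)\le1/16$.

By \eqref{eq:sqrt}, $\E\sqrt{q_0(t_0)q_0(t\wedge t')}\ge e^{-1/20}\E q_0$. By Cauchy--Schwarz, the
event $t'<t$ contributes at most $\E q_0/4$. Since $q_0(t_0)\le1/\eta(t_0)$, letting $R\to\infty$
gives
\[
\E\sqrt{q_0(t)}\ge\tfrac12\,\bar q\sqrt{\eta(t_0)}\qquad(t\ge t_0).
\]

\emph{The spectral type.} Apply this bound at $(E',\lambda'+\eta)$. It shows that
$\E(\Im(H_{\lambda'}-E'-i\eta)^{-1}_{00})^{1/2}$ is bounded below for all small $\eta$ and all
$(E',\lambda')$ in a neighbourhood $I\times I'$. These square roots have bounded second moments.
So for almost every $E'\in I$, the boundary value of the imaginary part is positive with positive
probability.

Jak\v si\'c and Last \cite[Theorem 1.1 and its corollaries]{JL} proved, for i.i.d.\ potentials with
a density on $\Z^d$, that the spectral measures of the vectors $\delta_x$ are almost surely
equivalent, and that the essential support of the absolutely continuous spectrum is non-random.
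Hence, almost surely, the diagonal Green function at $0$ has a finite non-real boundary value at
almost every point of $I$. The set of such points carries no singular spectrum, and by the rank-one
formula it does not depend on $V_0$. By spectral averaging over $V_0$, its complement in $I$ almost
surely has zero spectral measure.
\end{proof}

\subsection{Diffusion}

\begin{theorem}\label{thm:diff}
Let $d\ge5$. Every diffusive pair $(E,\lambda)$ belongs to $\mathcal A$.
\end{theorem}

\begin{proof}
Let $t_*\to\infty$ along a sequence that realizes the lower limit in Definition~\ref{def:diff}. For
each $t_*$ take a torus so large that the expectations used below, for times up to $2t_*$, are
within $o(1)$ of their values on $\Z^d$. In Steps 1 and 2, $t$ is uniformly distributed on
$[0,t_*]$, limits are in probability, and lengths are measured in units of $\eta(t)^{-1/2}$.

\emph{Step 1: individual rows are diffusive.} Fix $k\in\R^d$, rounded to a wave number of the
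torus. Let $\hat\nu_0(k)=\sum_y\nu_0(y)e^{ik\cdot y}$ and $F(s)=1-\sE_{t+s}\hat\nu_0(k)$. Applied
to a plane wave, \eqref{eq:ohm} reads
\[
F'=F-F^2-\operatorname{Var}_{t+s}\hat\nu_0(k).
\]
By hypothesis $F(s)$ tends to $De^s|k|^2/(1+De^s|k|^2)$, which solves $F'=F-F^2$. So the integral of
the variance over $0\le s\le1$ tends to $0$. Integrating over $k$, we find that $\nu_0$ tends weakly
to $\mathsf Y_D$ in probability. By reversibility the same holds for the centred rows met along any
fixed number of steps.

\emph{Step 2: levels diverge.} Let $f$ be the indicator of a ball of radius $2\varrho$ about a point
$p\ne0$, and let $X=\nu_0(f)$ at time $t+s$. Under the weight $q_0$, the drift of $X$ is
$(\nu^2f-\nu f)(0)$. By Step 1, both $X$ and its drift have non-random limits. It\^o's formula for
$X^2$ then shows that the mean of
\begin{equation}\label{eq:QV}
\sum_am_a\int\rho_0\,(X'-X)^2\,\frac{du}\pi ,
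\end{equation}
integrated over $0\le s\le1$, tends to $0$. Here $X'$ is the value after the jump, so
$\rho_0X'=\|f(\phi_0-\omega\sigma_{0a}\phi_a)\|^2$.

Fix $\eps\in(0,1)$. The density of $\mathsf Y_D$ is of order $|x|^{2-d}$ near the origin. So with
probability tending to one, $X\le C_p\varrho^d$, while $\nu_a(f)\ge c\varrho^2$ for all $a$ with
$|a-p|\le\varrho$, apart from a set of $\nu_0$-mass $o(1)$. Take such an $a$ with
$|\sigma_{0a}|\ge\eps$, and let $|u|\le1$. If $\varrho$ is small in terms of $\eps$ and $p$, then
$\rho_0X'\ge c|\sigma_{0a}|^2\varrho^2$. Since $\rho_0\le4|\sigma_{0a}|^2/\eps^2$, also
$X'\ge c\eps^2\varrho^2\ge2X$. So $a$ contributes at least $c\eps^2\varrho^4\nu_0(a)$ to
\eqref{eq:QV}. Covering an annulus by finitely many balls gives
$\nu_0(|\sigma_{0a}|\ge\eps)\to0$. Thus $h_0\to\infty$.

There is also an upper bound, at every large time $t$:
\begin{equation}\label{eq:upper}
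\sP_t\big(h_{0y}>(d/2-1+\eps)t\big)\to0\qquad\text{for every }\eps>0 .
\end{equation}
To see this, use a torus with $R\asymp\ell^{1+\eps/d}$. There the Efron--Stein inequality gives
$\E m(\T)^2\le N^2+CR^d\le2N^2$. So $\sP_t(h_{0y}>h)\le2Ne^{-h}$, and Lemma~\ref{lem:local}
transfers the bound.

\emph{Step 3: few pairs are narrow.} Fix $0<v<v'<d/2-1$, and take $g_t(h)=g_*((h-vt)/t_*)$, so
that $\gamma=1/t_*$. Outside an open set of times of measure $o(t_*)$, the conclusions of Steps 1
and 2 hold uniformly. At these times $w_0\le\gamma$, and $w_0\ge c_d\gamma$ with probability
$1-o(1)$. So the first condition in \eqref{eq:regular} holds, and weighted and unweighted
probabilities are comparable.

Let such a time be quiet, and let $\eps'>0$. Draw $a$ from $Q'_0$ and $y$ from $\nu_a$. By Step 1
and \eqref{eq:q2} there is $L$, independent of $T$, such that $|a-y|\le L$ and $h_{ay}\ge h_y-L$
with probability at least $1-\eps'$. With probability at least $1-2\eps'$, such last steps then
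supply half of $Q_0(y)$. In that case
\[
e^{-\hat h_{0y}}\le2Ke^{L-h_y}\,Q_0'\{a:|a-y|\le L\}.
\]
By Step 1 and \eqref{eq:Q}, $Q_0\to\mathsf Y_{KD}$ and
$Q'_0\to K^{-1}\delta_0+\theta_1\mathsf Y_{KD}$. For large $T$, the last factor is therefore at most
$C_{\eps'}K^{-d/2}$, with probability at least $1-\eps'$. Hence
$\hat h_{0y}\ge h_y+(d/2-1)T-C_{\eps'}$ with probability at least $1-3\eps'$. Choosing $\eps'$
small and then $T$ large gives the second condition in \eqref{eq:regular}.

\emph{Step 4: the criterion holds.} Apply \eqref{eq:continue} with $t_1=0$ and $t_2=t_*$, taking
$b=\gamma$ on the exceptional times and $b=0$ elsewhere. It gives $t\in[t_*,t_*+T]$ with
\[
\sE_t\,g_*\Big(\frac{h_{0y}-vt}{t_*}\Big)\ge W(0)-o(1)=g_*(0)-o(1).
\]
By \eqref{eq:upper}, the argument of $g_*$ is at most $\eps+o(1)$ in probability, where now
$\eps=d/2-1-v$. So it lies below $-\kappa/8$ with probability at most $C\eps/\kappa+o(1)$. Since
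$\log(n\ell^{-\kappa})=(d/2-1-\kappa/2)t+O(1)$, a small enough $\eps$ gives \eqref{eq:crit}.
\end{proof}

\subsection{The mobility edge}

\begin{corollary}\label{cor:edge}
Let $d\ge5$ and let $(E,\lambda)$ be a mobility edge.
\begin{enumerate}
\item The pair is not diffusive. In particular, \eqref{eq:pole} fails for every $D>0$.
\item For all small $\eta$, a mean fraction at least $\eps_0$ of the intensity $|G_{0y}|^2$ is
carried by a random set of mass $m$ at most $n\ell^{-\kappa}$.
\item Suppose $(E_j,\lambda_j)\to(E,\lambda)$, and \eqref{eq:pole} holds at $(E_j,\lambda_j)$ with
constants $D_j$ bounded away from $0$. Then for some $k$ the convergence in \eqref{eq:pole} is not
uniform in $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $\mathcal A$ is open, so it does not contain $(E,\lambda)$. Part 1 is
Theorem~\ref{thm:diff}. Part 2 is Theorem~\ref{thm:crit}, because $m\{y:h_{0y}<h\}\le e^h$. In
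part 3 the $D_j$ are bounded by Lemma~\ref{lem:local}, so a subsequence converges. The left side of
\eqref{eq:pole} is continuous in $(E,\lambda)$. Uniform convergence would therefore give
\eqref{eq:pole} at the edge.
\end{proof}

\section{Discussion}

\subsection{The hypotheses}

The regularization \eqref{eq:G} matters little. Fix $E$, and suppose \eqref{eq:pole} holds for the
resolvent $(H_\lambda-E-i\eta)^{-1}$, with a constant $D(\lambda)$, for all $\lambda$ in a bounded
measurable set $I'$. Dominated convergence and the continuity of translations in $L^1$ give
$\int_{I'}\operatorname{dist}(\mathsf L_t,\mathsf Y_{D(\lambda)})\,d\lambda\to0$. By Fatou's lemma,
$(E,\lambda)$ is diffusive, and hence in $\mathcal A$, for almost every $\lambda\in I'$.

Mobility edges do exist in the model. Let $U=0$ and $2d-2<|E|<2d$. The Fermi surface then has
positive curvature, and stationary phase gives $|G_{0y}|\le C(1+|y|)^{-(d-1)/2}$ at $t=0$,
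uniformly in small $\lambda$. Here $\ell=1/\lambda$ and $n\asymp\ell^{d-1}$, so the probability in
\eqref{eq:crit} is $O(\lambda^{\kappa/(d-1)})$. Thus $\mathcal A$ is not empty. Its complement
contains the localized regime of \cite{AM}.

\subsection{What remains open}

The restriction $d\ge5$ comes from concentration: the mass $R^{d-2}$ of a diffusive cube has to
exceed the fluctuation bound $R^{d/2}$. The Cauchy summand is what makes $G$ an exact martingale.

Finally, \eqref{eq:pole} says more than that the Kubo conductivity is positive. The conductivity
determines only the second moment of $\mathsf L_t$. If its positivity could be shown to imply
Definition~\ref{def:diff}, then Theorem~\ref{thm:diff} would show that the conductivity is zero at
every mobility edge.

\appendix
\section{Two elementary integrals}

\begin{lemma}\label{lem:int}
Let $\rho=\|\phi-\omega\alpha\phi'\|^2$ for unit vectors $\phi,\phi'$ and $\omega=1/(u+i)$. Then
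\[
\int\log^2\!\rho\;e^{|\log\rho|/5}\,du\le C|\alpha|^2,\qquad
\int\Big(\frac{1+|\alpha|^2}{\rho}\Big)^{1/10}|\omega|^2\,du\le C .
\]
Moreover, $\log\rho$ differs from its real-linear Taylor term in $\omega$ by at most
$C(\log^2\!\rho+|\omega\alpha|^2)$.
\end{lemma}

\begin{proof}
We have $|1-|\omega\alpha||\le\sqrt\rho\le1+|\omega\alpha|$. Consider three regions.

Where $|\omega\alpha|\le1/2$, we have $|\log\rho|\le C|\omega\alpha|$. This region has
$|\omega|^2du$-measure at most $C/(1+|\alpha|)$.

The region $1/2\le|\omega\alpha|\le2$ is empty unless $|\alpha|\ge1/2$. There
$\int|1-|\omega\alpha||^{-p}du\le C_p|\alpha|$ for $p<1/2$, since the zeros of $1-|\omega\alpha|$
are at most quadratic in $u/|\alpha|$. Also $|\omega|^2\le4/|\alpha|^2$ there.

Where $|\omega\alpha|\ge2$, we have $\rho\asymp|\alpha|^2/(1+u^2)$, and the two integrals are at
most $C|\alpha|$ and $C$.

The last claim is Taylor's formula in the first region. Elsewhere it is immediate, because the
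linear term has modulus at most $2|\omega\alpha|$.
\end{proof}

In the proof of Lemma~\ref{lem:drift}, the first integral gives
$\int\mathcal L^2du\le CA^2$. The second, with Cauchy--Schwarz, gives the bound on $e^{\xi/20}$.

\end{document}
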